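\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\sk}{\par\smallskip}
\newcommand{\ms}{\par\medskip}
\newcommand{\bs}{\par\bigskip}
\newcommand{\skn}{\par\smallskip\noindent}
\newcommand{\msn}{\par\medskip\noindent}
\newcommand{\bsn}{\par\bigskip\noindent}
\newcommand{\ges}{\geqslant}
\newcommand{\les}{\leqslant}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Vb}{\overline{\mathcal V}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\kk}{{\mathfrak k}}
\newcommand{\Ut}{\widetilde{U}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\DR}{{\rm DR}}
\newcommand{\Ker}{{\rm Ker}\,}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\begin{document}
\title[Frontier Hodge bundles]{Abundance of frontier Hodge bundles\\and real multiplication}
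\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For a flat projective family with Du~Bois fibers over a normal projective variety, for instance a family of stable varieties, we prove a dichotomy for the determinants of the frontier Hodge bundles. Such a line bundle is either abundant, with Iitaka fibration given by a period map, or none of its positive powers has a non-zero section. In the second case the monodromy group has a factor with real multiplication, and one of its real period maps is a generic submersion to a Hermitian symmetric domain. This never happens for surfaces, and it does happen for stable threefolds. The dichotomy holds for the Hodge line bundles of any polarizable integral variation of Hodge structure.

As a consequence, if the simple factors of the monodromy group are absolutely simple, the periods of holomorphic forms have the same generic rank as the period map of the whole transcendental Hodge structure. The proof rests on an algebraicity criterion for the null foliation of the Hodge metric.
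\end{abstract}
\maketitle

\centerline{\bf Introduction}
\bsn
To compare a geometric compactification of a moduli space with a period map, one needs a part of the Hodge structure which survives on the singular fibers. Kerr, Laza and Saito \cite{KLS}, with this comparison in view, showed that the {\it frontier} Hodge numbers are invariant under degenerations to rational singularities. In the algebraic setting, if $f:X\to S$ is flat and projective with Du~Bois fibers, the sheaves $R^jf_*\OO_X$ are locally free and commute with base change \cite{DB}, \cite[Theorem 7.8]{KK}. This covers families of stable varieties \cite[6.32]{Ko2}. So we have the {\it frontier line bundles}
$$\la_j:=(\det R^jf_*\OO_X)^{-1}.$$
For Cohen-Macaulay fibers of dimension $n$ we have $\la_n=\det f_*\om_{X/S}$. The basic question is whether the powers of $\la_j$ define a map, and whether this map is a period map.
\sk
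Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT} proved that the {\it Griffiths bundle} $\bigotimes_p\det F^p$ is semiample, as conjectured in \cite{GGLR}. This answers the question for $j\les2$, see Remark~(2.3). For $j\ges3$ the Griffiths bundle involves the interior Hodge numbers, which are controlled only under stronger conditions on the singularities, see \cite{Pa}. For the deepest Hodge line bundle alone, \cite[Theorem 1.6]{BFMT} gives semiampleness under two hypotheses, {\it integrability} and {\it torsion combinatorial monodromy}. They are verified there for Calabi-Yau fibers, the first by means of Ambro's work \cite{Am} (see also \cite{HLS}), and examples show that neither can be dropped. We describe the obstruction to integrability for arbitrary families.
\sk
Let $S$ be a normal projective variety over $\C$. On a dense open subset, let $h_w$ be the rank of $\Gr_F^0\Gr^W_wR^jf_*\Q$. The deepest Hodge bundle of
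$$\textstyle\bigotimes_w\bigwedge^{h_w}\Gr^W_wR^jf_*\Q$$
has rank one, and the polarizations identify it with $\la_j$. Let $\T_j$ be the smallest rational subvariation containing it, and let $r_j$ be the dimension of the period image of $\T_j$.
\sk
A $\Q$-simple factor $H$ of the adjoint connected monodromy group of a variation is the restriction of scalars of an absolutely simple group over a totally real field $E$. Its period map $\phi_H$ has one component $\phi_i$, with values in a domain $D_i$, for each real place of $E$, see (1.2). We call $H$ {\it exceptional} if some $D_i$ is a Hermitian symmetric domain and the generic ranks satisfy
$$0<\dim D_i={\rm rank}\,\phi_i<{\rm rank}\,\phi_H.
\leqno(1)$$
Then $H$ is non-compact at two or more places, so that $E\ne\Q$. Write $\kappa$ for the Iitaka dimension and $\nu$ for the numerical dimension. Our main result is as follows.
\msn
{\bf Theorem~1.} {\it Let $f:X\to S$ be a flat projective morphism with Du~Bois fibers onto a normal projective variety. Then $\la_j$ is nef, and exactly one of the following holds.
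\skn
{\rm (A)} We have $\kappa(\la_j)=\nu(\la_j)=r_j$, and the Iitaka fibration of $\la_j$ is birational to the Stein factorization of the period map of $\T_j$.
\skn
{\rm (B)} We have $\kappa(\la_j)=-\infty$ and $\nu(\la_j)<r_j$, and $\T_j$ has an exceptional factor $H$.
\skn
Case {\rm (B)} requires $j\ges3$. If $j=3$, we can choose $H$ so that its period map takes values in a Shimura variety.}
\ms
In particular, a single non-zero section of a positive power of $\la_j$ forces abundance. Case (A) has the following consequence, which is a generic local Torelli theorem for holomorphic forms. The {\it transcendental part} of $R^jf_*\Q$ is the smallest rational subvariation containing $H^{j,0}$.
\msn
{\bf Corollary~1.} {\it In Theorem~$1$, assume that the general fiber is smooth, and that all the $\Q$-simple factors of the connected monodromy group of $R^jf_*\Q$ are absolutely simple. Then the following are equal\,$:$ the Iitaka dimension of $\la_j$, the generic rank of the map $s\mapsto H^{j,0}(X_s)$, and the dimension of the period image of the transcendental part of $R^jf_*\Q$.}
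\msn
{\bf Remark~1.} The equality of the last two numbers is a global phenomenon. Take a one-parameter germ of a variation with Hodge numbers $(1,h,h,1)$, $h\ges2$, whose lines $F^3$ span the whole space. Keep $F^3$, and let $F^2$ move among all nearby Lagrangian subspaces containing $F^3$ and its derivative. This is a germ of a variation with $1+h(h{-}1)/2$ effective parameters, although $F^3$ depends on only one of them.
\ms
Together with \cite{BFMT}, the dichotomy gives a criterion for the Iitaka fibration to be a morphism which makes no reference to Hodge theory.
\msn
{\bf Corollary~2.} {\it In Theorem~$1$, $\la_j$ is semiample if and only if
\skn
{\rm (a)} its pull-back to the normalization of any irreducible subvariety of $S$ has $\kappa\ges0$, and
\skn
{\rm (b)} its pull-back to a projective nodal curve is torsion whenever it is numerically trivial.
\skn
Condition {\rm (a)} can fail only on subvarieties over which the family has an exceptional factor.}
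\ms
These are deduced from a statement on variations of Hodge structure. By an {\it integral variation} we mean a polarizable variation of pure $\Q$-Hodge structure whose monodromy preserves a lattice.
\msn
{\bf Theorem~2.} {\it Let $U$ be the complement of a simple normal crossing divisor in a smooth projective variety $S$. Let $\V$ be an integral variation on $U$ with unipotent local monodromies, whose deepest Hodge bundle $L$ has rank one. Let $\la$ be the canonical extension of $L$ to $S$, let $\T\subset\V$ be the smallest rational subvariation containing $L$, and let $r$ be the dimension of the period image of $\T$. Then either
$$\kappa(\la)=\nu(\la)=r,
\leqno(2)$$
or $\kappa(\la)=-\infty$, $\nu(\la)<r$, and $\T$ has an exceptional factor.}
\ms
By taking exterior and tensor powers, this applies to $\bigotimes_p(\det F^p)^{a_p}$ for any integral variation and any integers $a_p\ges0$. Finally we show that case (B) occurs on moduli spaces of stable varieties as soon as Theorem~1 allows it.
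\msn
{\bf Theorem~3.} {\it For every $n\ges3$ there is a family $f:X\to S$ of $n$-dimensional stable varieties over a smooth projective variety, whose general fiber has rational singularities, such that
$$\nu(\det f_*\om_{X/S})=1,\qquad\kappa(\det f_*\om_{X/S})=-\infty.
\leqno(3)$$
For $n=3$ the fibers have geometric genus one.}
\msn
{\bf Remark~2.} We do not prove that $H$ can be chosen of Shimura type when $j\ges4$. The argument gives no control there of the real factors which act trivially on the holomorphic forms. The presence of an exceptional factor is necessary for (B), but not sufficient, as the Griffiths bundle of a Hilbert modular surface shows. We use determinants to define $\T_j$ because a frontier bundle may contain a flat unitary summand with infinite monodromy \cite{CD}, which $\la_j$ does not see.
\msn
{\bf Remark~3.} The dichotomy is modeled on the role of Hilbert modular foliations as the exceptions to abundance for foliated surfaces \cite{Mc,Br}, and on the results of Corlette-Simpson \cite{CS} for rank two local systems and of Touzet \cite{To} for codimension one foliations. Two ideas of the proof are borrowed. Non-closed leaves of a Riemannian foliation produce transverse Killing fields, as in Molino's theory \cite{Mo}. Monodromy makes a stabilizer normal, as in the proofs of Ax-Schanuel theorems \cite{BT}. Our foliation is neither regular nor complete, and we pass from closed leaves to algebraic ones by a volume estimate.
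\ms
Section 1 collects the facts needed on Hodge metrics and monodromy, and proves the algebraicity criterion. Section 2 contains the proofs of the statements above.
\bs\bs
\vbox{\centerline{\bf 1. Hodge line bundles and null foliations}
\bsn
This section recalls the curvature and the monodromy of Hodge bundles, and gives a criterion for the null foliation to have algebraic leaves.}
\msn
{\bf 1.1.~Curvature.} Let $S,U,L,\la$ be as in Theorem~2. Put $d=\dim S$ and $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, and fix a K\"ahler form $\eta$ on $S$. Let $Q$ be the flat Hermitian form given by the polarization, with the sign making it positive on $L$. Let $\theta$ be the Higgs field. For a local holomorphic frame $\ell$ of $L$, the Chern form of the Hodge metric is $\Theta=-dd^c\log Q(\ell,\ell)$. Up to a positive constant, its value on a tangent vector $v$ is
$$-Q\bigl(\theta(v)\ell,\theta(v)\ell\bigr)/Q(\ell,\ell).
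\leqno(1.1.1)$$
This is non-negative, and vanishes exactly when $\theta(v)\ell=0$.
\sk
We use two known global facts. First, the Hodge metric extends to a singular metric on $\la$ with plurisubharmonic local weights, and $\la$ is nef \cite{FF2}. Second, Chern numbers are computed by the Chern form \cite[\S5]{CKS}, \cite[\S5]{Ko1}:
$$\textstyle\int_U\Theta^a\wedge\eta^{d-a}=c_1(\la)^a\cdot[\eta]^{d-a}\qquad(0\les a\les d).
\leqno(1.1.2)$$
In particular, $\nu(\la)$ is the generic rank of $\Theta$.
\msn
{\bf Lemma~1.1.} {\it Let $0\ne\sigma\in H^0(S,\la^m)$ with $m>0$, and put $u=\log\|\sigma\|^2$. Then $\partial u$ vanishes on the kernel of $\Theta$ at every point of $U$ where $\sigma\ne0$ and $\Theta$ has rank $\nu:=\nu(\la)$.}
\msn
{\it Proof.} We may assume $\nu<d$. If $\varphi$ is a local weight of the Hodge metric, the functions $\log(e^{m\varphi}+|\sigma|^2)$ are plurisubharmonic, and are the weights of a singular metric on $\la^m$. Its curvature current $\Theta'$ is smooth on $U$. Where $\sigma\ne0$, we have
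$$\Theta'=\frac{m}{1+e^u}\,\Theta+\frac{e^u}{(1+e^u)^2}\,\frac{\sqrt{-1}}{2\pi}\,\partial u\wedge\bar\partial u.
\leqno(1.1.3)$$
For $\varepsilon>0$ the class $\alpha_\varepsilon=m\,c_1(\la)+\varepsilon[\eta]$ contains a K\"ahler form $\om_\varepsilon$. Write $\Theta'+\varepsilon\eta=\om_\varepsilon+dd^c\chi$. The functions $\max(\chi,-k)$ are bounded and $\om_\varepsilon$-plurisubharmonic, so their Bedford-Taylor products are positive and have the cohomological mass. Restricting to the open sets $U\cap\{\chi>-k\}$ and letting $k\to\infty$, we get
$$\textstyle\int_U\Theta'^{\,\nu+1}\wedge\eta^{d-\nu-1}\les\alpha_\varepsilon^{\nu+1}\cdot[\eta]^{d-\nu-1}.$$
The right-hand side tends to $0$ with $\varepsilon$. So $\Theta'$ has rank at most $\nu$ on $U$, and the assertion follows from (1.1.3).\qed
\msn
{\bf 1.2.~Monodromy factors.} Let $\V$ be a finite direct sum of integral variations on a smooth quasi-projective variety $U$. After a finite \'etale covering, its algebraic monodromy group is connected. This group is semisimple \cite[4.2.9]{De1}, and it is a normal subgroup of the Mumford-Tate group at any Hodge generic point \cite[Theorem 1]{An}. The points which are not Hodge generic form a set of measure zero. Let $\g$ be the Lie algebra of the monodromy group, and let $G$ be its adjoint group.
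\sk
By normality, $\g$ is a subvariation of ${\rm End}\,\V$ of weight $0$. Let $\g^a\subset\g_\C$ be the part of type $(a,-a)$ at a point $s$ of the universal covering. Since $\g$ is semisimple, there is a unique $h_s\in\g_\C$ such that ${\rm ad}\,h_s=a$ on $\g^a$. By \cite[Proposition 1.13]{De2}, $\V_\C$ is a direct sum of complex subvariations with irreducible monodromy. On each of them the Hodge grading operator differs from $h_s$ by a scalar, by Schur's lemma. Taking traces, we see that this scalar is independent of $s$. The derivative of the grading operator along a vector $v$ of type $(1,0)$ is $\theta(v)$. Hence
$$\theta(v)\in\g^{-1}.
\leqno(1.2.1)$$
The dimension of the period image is the generic rank of $\theta$.
\sk
The Cartan involution $\exp(\pi\sqrt{-1}\,{\rm ad}\,h_s)$ is inner. Therefore the simple factors of
$$\textstyle\g_\R=\bigoplus_i\g_i$$
are absolutely simple, and the field $E$ attached to a $\Q$-simple factor is totally real. Write $G_i$, $h_{i,s}$, $\theta_i$, $\g_i^a$ for the components. The domain $D_i$ is the $G_i(\R)^+$-conjugacy class of $h_{i,s}$, and $\theta_i$ is the differential of $\phi_i:s\mapsto h_{i,s}$. If $\g_i^{-1}\ne0$, then $G_i$ is non-compact. If moreover $\g_i^a=0$ for $|a|\ges2$, then $D_i$ is a Hermitian symmetric domain with tangent space $\g_i^{-1}$.
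\sk
For a simple ideal $\hh\subset\g$ over $\Q$, let $\theta_\hh$ be the component of $\theta$ in $\hh_\C$. We say that $\hh$ {\it meets} a set of indices $K$ if $\g_i\subset\hh_\R$ for some $i\in K$.
\msn
{\bf Lemma~1.2.} {\it Let $\Lambda\subset U$ be a connected smooth locally closed algebraic subvariety containing a Hodge generic point of $U$. Let $\g_\Lambda\subset\g$ be the monodromy Lie algebra of $\V|_\Lambda$, and let $\hh\subset\g$ be a simple ideal over $\Q$. Then either $\hh\subset\g_\Lambda$, or $\theta_\hh$ vanishes on the tangent bundle of $\Lambda$.}
\msn
{\it Proof.} The variations $\V$ and $\V|_\Lambda$ have the same generic Mumford-Tate group. By the normality theorem for $\Lambda$, the subalgebra $\g_\Lambda$ is an ideal of $\g$ over $\Q$. If it does not contain $\hh$, it commutes with $\hh$. Then the variation $\hh|_\Lambda$ has finite monodromy, and its Hodge filtration is flat by the theorem of the fixed part \cite[7.22]{Sc}. Thus ${\rm ad}\,\theta(v)$ kills $\hh$ for $v$ tangent to $\Lambda$, which means that $\theta_\hh(v)=0$.\qed
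\msn
{\bf 1.3.~Algebraicity of leaves.} The setting of this subsection involves no Hodge theory. Let $U$ be a dense Zariski-open subset of a smooth projective variety $S$ of dimension $d$, with K\"ahler form $\eta$. Let $M$ be a finite-dimensional complex vector space with a non-degenerate Hermitian form $Q$, and let ${\mathcal G}$ be a closed subgroup of ${\rm U}(M,Q)$. Consider a representation of $\pi_1(U)$ with image $\Gamma\subset{\mathcal G}$, not necessarily discrete. Let $\Ut\to U$ be the connected covering with group $\Gamma$.
\sk
Let $\psi:\Ut\to\PP(M)$ be an equivariant holomorphic map of constant rank $\nu$. We assume:
\skn
(i) The lines $\psi(s)$ are $Q$-positive, and span $M$.
\skn
(ii) The form $\Theta=-dd^c\log Q(\ell,\ell)$, where $\ell$ is a local holomorphic lift of $\psi$, is semipositive with kernel $\Ker d\psi$.
\skn
(iii) We have $\int_U\Theta^\nu\wedge\eta^{d-\nu}<\infty$.
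\skn
The {\it null foliation} is $\Ker d\psi$. It descends to $U$.
\sk
Let $\Psi$ denote either $\psi$ itself, or an equivariant holomorphic lift $\sigma:\Ut\to M\setminus\{0\}$ of $\psi$ with $\Ker d\sigma=\Ker d\psi$. An element $Y\in{\rm End}\,M$ defines holomorphic vector fields on $M$ and $\PP(M)$. We say that $Y$ is {\it tangent to} $\Psi$ if
$$Y_{\Psi(s)}\in d\Psi(T_s\Ut)\qquad\hbox{for all}\,\,\,s\in\Ut.
\leqno(1.3.1)$$
It suffices to check this on a non-empty open subset, since $Y$ gives a holomorphic section of the vector bundle ${\rm Coker}\,d\Psi$.
\msn
{\bf Proposition~1.3.} {\it Assume that no non-zero element of ${\rm Lie}\,{\mathcal G}$ is tangent to $\Psi$. Then the leaf of the null foliation through almost every point of $U$ is a closed algebraic subvariety of $U$.}
\msn
{\it Proof.} We may assume $0<\nu<d$. Any point of $\Ut$ has a neighborhood $Z\times P$, with $Z,P$ polydisks, on which $\psi$ is the projection to $Z$ followed by an embedding $\iota:Z\to\PP(M)$. There $\Psi$ also factors through an embedding $\Psi_Z$ of $Z$. Choose a holomorphic lift $\ell:Z\to M\setminus\{0\}$ of $\iota$. By (ii),
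$$\om_Z:=-dd^c\log Q(\ell,\ell)$$
is a real analytic K\"ahler form on $Z$. Let $x_0\in Z$ be the projection of the given point. Write $B(x,t)$ for the metric balls, and put $Z_t=B(x_0,t)$. Choose $\delta>0$ so that $Z_{6\delta}$ is relatively compact in $Z$, and so that $\exp_x$ is a diffeomorphism from the ball of radius $4\delta$ onto $B(x,4\delta)$ for every $x\in Z_\delta$.
\sk
Let $\Omega\subset\Ut$ be the union of the leaves meeting $Z_\delta\times P$. It is open. The map
$$p:=\iota^{-1}\circ\psi:\Omega\to Z_\delta$$
is a submersion, each of its fibers is one leaf, and $\Psi=\Psi_Z\circ p$ on $\Omega$. The main point is the finiteness of the set
$$\Sigma:=\{\gamma\in\Gamma\mid\gamma\Omega\cap\Omega\ne\emptyset\}.$$
Note that $\Sigma$ is stable under inversion.
\sk
Let $\gamma\in\Sigma$. Take $s\in\Omega$ with $\gamma s\in\Omega$, and put $x=p(s)$, $y=p(\gamma s)$. Since $p$ is open and $\Psi$ is equivariant, there is a germ of a biholomorphism $\tau:(Z,x)\to(Z,y)$ with
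$$\gamma\circ\iota=\iota\circ\tau,\qquad\gamma\circ\Psi_Z=\Psi_Z\circ\tau.
\leqno(1.3.2)$$
It is an isometry of $\om_Z$, because $\gamma$ preserves $Q$. So $\tau=\exp_y\circ\,d\tau_x\circ\exp_x^{-1}$ near $x$. This formula extends $\tau$ to a real analytic map $B(x,4\delta)\to B(y,4\delta)$ preserving the distance to the center. The identities (1.3.2) persist by analytic continuation. By the triangle inequality we obtain
$$\gamma\,\Psi_Z(Z_t)\subset\Psi_Z(Z_{t+2\delta})\qquad(\gamma\in\Sigma,\,\,t\les3\delta).
\leqno(1.3.3)$$
\sk
For $z\in Z_\delta$ we have $\tau z\in Z_{3\delta}$, and $\gamma\ell(z)=c\,\ell(\tau z)$ for a scalar $c$ with
$$|c|^2=Q\bigl(\ell(z),\ell(z)\bigr)\big/Q\bigl(\ell(\tau z),\ell(\tau z)\bigr).$$
Hence the vectors $\gamma\ell(z)$ are bounded independently of $\gamma\in\Sigma$. The $\ell(z)$ with $z\in Z_\delta$ span $M$, by (i) and the connectedness of $\Ut$. So $\Sigma$ is bounded in ${\rm End}\,M$. As ${\mathcal G}$ is closed in ${\rm End}\,M$, the set $\Sigma$ is relatively compact in ${\mathcal G}$.
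\sk
Suppose that $\Sigma$ is infinite. Take a convergent sequence of distinct elements $\gamma_k\in\Sigma$, and put $g_k=\gamma_k^{-1}\gamma_{k+1}$. Then $g_k\ne1$ and $g_k\to1$. Applying (1.3.3) twice gives
$$g_k\Psi_Z(Z_\delta)\subset\Psi_Z(Z_{5\delta}).$$
Write $g_k=\exp(t_kY_k)$, where $Y_k\in{\rm Lie}\,{\mathcal G}$ has norm one and $0<t_k\to0$. Passing to a subsequence, we may assume $Y_k\to Y\ne0$. For $z\in Z_\delta$, we have in a chart
$$Y_{\Psi_Z(z)}=\lim_k\,t_k^{-1}\bigl(g_k\Psi_Z(z)-\Psi_Z(z)\bigr).$$
This vector is tangent to the submanifold $\Psi_Z(Z)$. So $Y$ is tangent to $\Psi$, contrary to the hypothesis. Thus $\Sigma$ is finite.
\sk
Every point of $U$ therefore has at most $|\Sigma|$ preimages in $\Omega$. Since $\Theta=p^*\om_Z$ on $\Omega$, Fubini's theorem and (iii) give
$$\int_{x\in Z_\delta}\Bigl(\int_{p^{-1}(x)}\eta^{d-\nu}\Bigr)\,\om_Z^\nu\,\les\,|\Sigma|\int_U\Theta^\nu\wedge\eta^{d-\nu}<\infty.
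\leqno(1.3.4)$$
For almost every $x\in Z_\delta$, the image $\Lambda\subset U$ of $p^{-1}(x)$ is thus a leaf of finite volume. In a small foliation chart of $U$, the volumes of the plaques have a positive lower bound. So $\Lambda$ meets such a chart in finitely many plaques, and is a closed submanifold of $U$. By Bishop's theorem \cite{Bi}, a closed analytic subset of $U$ of pure dimension and finite volume has analytic closure in $S$. Hence $\Lambda$ is algebraic by Chow's theorem. Countably many of the sets $Z_\delta\times P$ cover $\Ut$, and the proposition follows.\qed
\msn
{\bf 1.4.~Du~Bois families.} Let $f$ be as in Theorem~1. Choose a projective alteration $S'\to S$, with $S'$ smooth, and the complement $U'$ of a simple normal crossing divisor, such that the $R^if_*\Q$ pull back to admissible variations of mixed Hodge structure $\V^i$ on $U'$ with unipotent local monodromies. Since the fibers are Du~Bois, we can shrink $U'$ so that $\Gr_F^0\V^i$ is the pull-back of $R^if_*\OO_X$. The following is known in various forms, and we give the argument in the generality needed.
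\msn
{\bf Lemma~1.4.} {\it The pull-back of $\la_j$ to $S'$ is the canonical extension of the deepest Hodge bundle of $\T_j$.}
\msn
{\it Proof.} The two line bundles are identified on $U'$. We must show that this identification has order zero along each boundary divisor. Both are compatible with restriction to a general curve transversal to that divisor. So we may assume that the base is a smooth curve $C$ with one boundary point $0$.
\sk
The total space $X$ is then Du~Bois, since its fibers are Du~Bois Cartier divisors \cite{KS}. Let $b$ denote the inclusions of $X\setminus X_0$ in $X$ and of $C\setminus\{0\}$ in $C$. The comparison of the Du~Bois complex with mixed Hodge modules \cite{Sa2} gives
$$\OO_X(-X_0)=\Gr_F^0\DR(b_!\Q_{h,X\setminus X_0}),$$
where $\Q_h$ denotes the constant object. The functor $\Gr_F^0\DR$ commutes with proper direct images, so that
$$(Rf_*\OO_X)(-0)=\Gr_F^0\DR(b_!f_*\Q_{h,X\setminus X_0}).
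\leqno(1.4.1)$$
Let $\Vb^i$ be the canonical extension of $\V^i$. By \cite[3.11]{Sa1}, the filtered de~Rham complex of $b_!\V^i$ is represented by
$$\Vb^i(-0)\to\Omega^1_C(\log0)\otimes\Vb^i(-0).$$
Its $\Gr_F^0$ is the single sheaf $\Gr_F^0\Vb^i(-0)$, because $\Gr_F^{-1}\Vb^i=0$. So (1.4.1) yields $R^jf_*\OO_X=\Gr_F^0\Vb^j$. By admissibility, the weight graded pieces of this bundle are the canonical extensions of $\Gr_F^0\Gr^W_w\V^j$. They are dual to those of $F^w\Gr^W_w\V^j$. It remains to take determinants.\qed
\bs\bs
\vbox{\centerline{\bf 2. Proofs of the main results}
\bsn
We first apply Proposition~(1.3) to the factors of the Hodge line, and then prove the theorems and corollaries.}
\msn
{\bf 2.1.~Factors of the Hodge line.} We work in the situation of Theorem~2. Passing to a finite Galois covering of $U$ does not change $\kappa$, $\nu$ or $r$. Indeed, canonical extensions are compatible with pull-back in the unipotent case, and the smallest subvariation containing $L$ on the covering is stable under the Galois group, so it is the pull-back of $\T$. Thus we may assume that the monodromy of $\T$ has connected Zariski closure and lies in a neat arithmetic group. We use the notation of (1.2) for $\T$.
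\sk
Let $m>0$ be divisible by the order of the center of the monodromy group. The deepest Hodge bundle $L^m$ of $\T^{\otimes m}$ has rank one, so it lies in an irreducible complex subvariation $M$. The center acts on $L$ by a character, hence trivially on $L^m$ and on $M$. So $M$ is an irreducible representation of $G_\C$, and
$$\textstyle M=\bigotimes_{i\in I}M_i,\qquad L_s^m=\bigotimes_{i\in I}L_{i,s}.
\leqno(2.1.1)$$
Here $I$ is the set of $i$ such that $\g_i$ acts non-trivially on $M$, the $M_i$ are non-trivial irreducible representations of $G_{i,\C}$, and $L_{i,s}\subset M_i$ is the eigenspace of $h_{i,s}$ for the largest eigenvalue. It has dimension one. We have
$$\hbox{every simple ideal $\hh\subset\g$ over $\Q$ meets $I$.}
\leqno(2.1.2)$$
Otherwise $\hh$ would kill $L^m$, hence $L$. The $\hh$-invariants of $\T$ would then be a proper rational subvariation containing $L$.
\sk
By Schur's lemma, the Hermitian form on $M$ is a tensor product of invariant Hermitian forms $Q_i$ on the $M_i$. We take $Q_i$ positive on $L_{i,s}$. For a non-empty subset $K\subset I$, define equivariant holomorphic maps on the universal covering by
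$$\textstyle\psi_i(s)=L_{i,s}\in\PP(M_i),\qquad\psi_K(s)=\bigotimes_{i\in K}L_{i,s}\in\PP\bigl(\bigotimes_{i\in K}M_i\bigr).$$
Then $d\psi_i(v)$ is the restriction of $\theta_i(v)$ to $L_{i,s}$. The curvature form $\Theta_i$ of $(L_i,Q_i)$ is given by (1.1.1) for $L^m$, with $\theta_i$ in place of $\theta$. It is therefore semipositive with kernel $\Ker d\psi_i$, and
$$\textstyle\sum_{i\in I}\Theta_i=m\Theta.
\leqno(2.1.3)$$
In particular $\nu(\la)$ is the generic rank of $\psi_I$, and $\nu(\la)\les r$.
\sk
The $\theta_i$ are algebraic, being obtained from the Higgs field by flat projectors. So $\psi_K$ has constant rank over a dense Zariski-open subset. There it satisfies (i) and (ii) of (1.3) with ${\mathcal G}=\prod_{i\in K}G_i(\R)$. Condition (iii) follows from (2.1.3) and (1.1.2).
\msn
{\bf Proposition~2.1.} {\it Let $\Psi$ be $\psi_K$ or a lift of it as in $(1.3)$, over a dense Zariski-open subset. Assume that no $\g_i$ with $i\in K$ is tangent to $\Psi$. If $\hh$ meets $K$, then at a general point}
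$$\Ker d\psi_K\subset\Ker\theta_\hh.$$
\skn
{\it Proof.} The elements of $\bigoplus_{i\in K}\g_i$ tangent to $\Psi$ form a subspace stable under the monodromy. By Zariski density it is an ideal, and so it is zero. By Proposition~(1.3), almost every point is Hodge generic and lies on an algebraic leaf $\Lambda$.
\sk
The lines $L_{i,s}$ with $i\in K$ are constant along a lift of $\Lambda$. Hence they are stable under $\g_\Lambda$. But $\g_i$ stabilizes no line of $M_i$. So $\hh\not\subset\g_\Lambda$, and Lemma~(1.2) shows that $\theta_\hh$ vanishes along $\Lambda$. The inclusion thus holds almost everywhere, and by continuity on the whole open subset where $\psi_K$ has maximal rank.\qed
\msn
{\bf Lemma~2.1.} {\it Let $i\in I$, and assume that $\g_i$ is tangent to $\psi_i$ over a dense Zariski-open subset. Then $\g_i^a=0$ for $|a|\ges2$, and $\g_i^{-1}\ne0$. At a general point, $\theta_i$ is surjective onto $\g_i^{-1}$, and $\Ker d\psi_i=\Ker\theta_i$.}
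\msn
{\it Proof.} Fix a general point $s$, and put $h=h_{i,s}$. Let $\ell$ span $L_{i,s}$. The image of $d\psi_i$ is a complex subspace, so the hypothesis gives
$$\g_{i,\C}\,\ell\subset\C\ell+\theta_i(T_sU)\,\ell.
\leqno(2.1.4)$$
Choose a Cartan subalgebra of $\g_{i,\C}$ containing $h$, and positive roots $\alpha$ with $\alpha(h)\ges0$. Then $\ell$ is a highest weight vector, of weight $\mu\ne0$. For a positive root $\alpha$, the root vector $Y_{-\alpha}$ satisfies $Y_{-\alpha}\ell\ne0$ if and only if $(\mu,\alpha)>0$. Since the top eigenspace of $h$ is a line, $\mu$ is orthogonal to all simple roots vanishing on $h$.
\sk
For the highest root $\beta$ we have $(\mu,\beta)>0$. Applying (2.1.4) to $Y_{-\beta}$ gives $\beta(h)=1$. This proves the first assertion. It also shows that exactly one simple root $\alpha_0$ is non-zero on $h$, so that $\mu$ is a positive multiple of the fundamental weight of $\alpha_0$. Consequently $(\mu,\alpha)>0$ for all roots with $\alpha(h)=1$. The map $Y\mapsto Y\ell$ is therefore injective on $\g_i^{-1}$. This gives the equality of the kernels, and surjectivity follows from (2.1.4).\qed
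\msn
{\bf 2.2.~Proof of Theorem~2.} Put $\nu=\nu(\la)$. Since $\nu\les r$, it is enough to prove three implications.
\msn
{\it If $\nu=r$, then $\kappa(\la)=r$.} By \cite[Theorem 1.1]{BBT}, the period map of $\T$ factors through a dominant morphism from $U$ to an algebraic variety of dimension $r$, closed in the period space. By neatness, $\T$ descends to a variation with unipotent local monodromies on a smooth dense open subset of this variety. Take a projective normal crossing compactification $P$ of that subset, and let $\la_P$ be the canonical extension of the deepest Hodge bundle. After blowing up $S$, we have a morphism $S\to P$, and $\la$ is the pull-back of $\la_P$. So $\la_P$ is nef of numerical dimension $r=\dim P$, that is, big. This proves (2). It also identifies the Iitaka fibration of $\la$ birationally with the Stein factorization of $S\to P$.
\msn
{\it If $\kappa(\la)\ges0$, then $\nu=r$.} We may assume $\g\ne0$, since otherwise $r=0$. Choose $m$ in (2.1) so that $\la^m$ has a section $\sigma\ne0$. Remove from $U$ the zeros of $\sigma$ and the locus where $\psi_I$ has rank less than $\nu$. Then $\sigma$ is an equivariant holomorphic lift of $\psi_I$ with values in $M\setminus\{0\}$. If $d\psi_I(v)=0$, then $d\sigma(v)=c\,\sigma$ with $c=\partial u(v)$, where $u=\log Q(\sigma,\sigma)$. By Lemma~(1.1) we have $c=0$. Hence
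$$\Ker d\sigma=\Ker d\psi_I.
\leqno(2.2.1)$$
\sk
Suppose that $\g_i$ is tangent to $\sigma$ for some $i\in I$. Then so is $\g_{i,\C}$. The element $h_{i,s}$ multiplies $\sigma(s)$ by the largest eigenvalue of a traceless non-scalar operator with real eigenvalues, hence by a positive number. So $\sigma(s)=d\sigma(v)$ for some $v$. Then $d\psi_I(v)=0$, contradicting (2.2.1).
\sk
Proposition~(2.1) therefore applies with $K=I$ and $\Psi=\sigma$. By (2.1.2) it gives $\Ker d\psi_I\subset\Ker\theta$ at a general point. Thus $\nu=r$.
\msn
{\it If $\nu<r$, there is an exceptional factor.} Let $J$ be the set of $i\in I$ satisfying the hypothesis of Lemma~(2.1), and put $K=I\setminus J$. If $i\in K$ and $\g_i$ were tangent to $\psi_K$, it would be tangent to $\psi_i$, by projection from the Segre variety. So Proposition~(2.1) applies to $\psi_K$ whenever $K$ is non-empty.
\sk
Since $\nu<r$, there is a simple ideal $\hh$ such that, at a general point,
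$$\Ker d\psi_I\not\subset\Ker\theta_\hh.
\leqno(2.2.2)$$
As $\Ker d\psi_I\subset\Ker d\psi_K$, Proposition~(2.1) shows that $\hh$ does not meet $K$. By Lemma~(2.1), every $i\in I$ with $\g_i\subset\hh_\R$ then has the following properties:
$$D_i\,\,\hbox{is Hermitian symmetric},\quad{\rm rank}\,\phi_i=\dim D_i>0,\quad\Ker d\psi_I\subset\Ker\theta_i.
\leqno(2.2.3)$$
There is such an $i$ by (2.1.2). Comparing (2.2.2) with (2.2.3), we see that $\Ker\theta_\hh$ is strictly smaller than $\Ker\theta_i$. This is condition (1), and Theorem~2 is proved.\qed
\msn
{\bf 2.3.~Proof of Theorem~1.} Nefness, $\kappa$ and $\nu$ are unchanged by pull-back under an alteration of a normal projective variety. So the dichotomy follows from Lemma~(1.4), Theorem~2 and the first step of (2.2). It remains to prove the assertions on $j$.
\sk
Assume that we are in case (B), and take $\hh$ as in (2.2.2). By semisimplicity, $\g$ is identified with an ideal of the monodromy Lie algebra of
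$$\textstyle\V:=\bigoplus_w\Gr^W_wR^jf_*\Q.$$
Let $\g_k\subset\hh_\R$ be a factor with $k\notin I$ and with non-trivial grading. It kills the line $\bigotimes_w\det\V^{w,0}_s$, so it preserves each Hodge component $\V^{w,0}_s$. Its elements of non-zero degree change the Hodge type, so they kill these subspaces. By simplicity, all of $\g_{k,\C}$ kills them. Since $\g_k$ is real, it also kills the $\V_s^{0,w}$.
\sk
Hence $\g_k$ acts faithfully on the orthogonal complement, whose Hodge types $(p,q)$ satisfy $1\les p\les j-1$. We conclude that
$$\g_k^a=0\qquad\hbox{for}\,\,\,|a|>j-2.
\leqno(2.3.1)$$
By (2.2.2--3), some factor $\g_k\subset\hh_\R$ with $k\notin I$ has $\theta_k\ne0$. So (2.3.1) forces $j\ges3$. If $j=3$, then (2.3.1) and Lemma~(2.1) show that $\hh$ has only the Hodge types $(-1,1)$, $(0,0)$, $(1,-1)$. Its period domain then defines a connected Shimura datum.\qed
\msn
{\bf Remark~2.3.} In weight $1$ the Griffiths bundle is $\det F^1$, and in weight $2$ it is $(\det F^2)^2$ up to torsion. So Lemma~(1.4) and \cite[Corollary 1.3]{BFMT} show that $\la_j$ is even semiample for $j\les2$. Here and below we use that semiampleness descends along an alteration of a normal variety, by taking norms of sections.
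\msn
{\bf 2.4.~Proof of Corollaries~1 and 2.} Under the hypothesis of Corollary~1 there is no exceptional factor, so $\kappa(\la_j)=\nu(\la_j)=r_j$. By (1.1) and the Pl\"ucker embedding, $\nu(\la_j)$ is the generic rank of $s\mapsto H^{j,0}(X_s)$. We have to identify $r_j$.
\sk
Write the monodromy Lie algebra of $R^jf_*\Q$ as $\g\oplus\kk$, where $\kk$ is the kernel of its action on $\T_j$. Each simple factor of $\kk_\R$ is defined over $\Q$. It is non-compact, because the monodromy is integral and Zariski dense. So its grading is non-trivial, and the argument of (2.3) shows that it kills $H^{j,0}$. The $\kk$-invariants form a rational subvariation, which thus contains the transcendental part. Conversely, $\T_j$ lies in an exterior power of the transcendental part. Hence both variations have monodromy Lie algebra $\g$. By (1.2.1), their Higgs fields have the same kernel. Corollary~1 follows.
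\sk
In Corollary~2, conditions (a) and (b) are clearly necessary, and the last assertion follows from Theorem~1. Assume (a) and (b). They are inherited by the alteration $S'$ of (1.4), and it suffices to prove semiampleness there. We apply \cite[Theorem 1.6]{BFMT}. It states that a line bundle $\la$ as in Theorem~2 is semiample if it satisfies (b) and is integrable. Integrability means that, for any irreducible subvariety $Z$ on which $\la$ is not big, the smallest rational piece of the graded limit variation along $Z$ containing $\la$ has a period map which is not generically finite.
\sk
This piece is an integral variation on a dense open subset of $Z$. On a normal crossing model of $Z$, the canonical extension of its deepest Hodge bundle is the pull-back of $\la$, by the theory of limit mixed Hodge structures (see \cite[\S5]{FF1}, \cite{BFMT}). By (a) and Theorem~2, its period image has dimension $\kappa(\la|_Z)$. This is less than $\dim Z$ when $\la|_Z$ is not big. So $\la$ is integrable.\qed
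\msn
{\bf 2.5.~Proof of Theorem~3.} We start from the \'etale cyclic coverings of degree $5$ of curves of genus $2$. Their Prym varieties are known to have real multiplication and fewer moduli than the curves, see \cite{AP}. We twist by two fixed curves so that only one real place contributes to the holomorphic $3$-forms.
\sk
By stable reduction there is a family of stable curves ${\mathcal C}\to S$ over a smooth projective variety, with a fiberwise action of $\mu_5$, such that the general fiber $C_s$ is a connected \'etale $\mu_5$-covering of a smooth curve $B_s$ of genus $2$, and $S\dashrightarrow M_2$ is dominant. (The action extends over $S$ because the automorphism scheme of a stable curve is finite.) The fixed locus of $\mu_5$ in the smooth locus of ${\mathcal C}/S$ is smooth over $S$, hence empty. So $\mu_5$ has only finitely many fixed points in every fiber.
\sk
Let $C_1,C_2$ be two copies of the smooth projective curve $y^2=x^5-1$. Let $\zeta\in\mu_5$ act on $C_1$ by $x\mapsto\zeta x$, and on $C_2$ by $x\mapsto\zeta^3x$. Index the characters of $\mu_5$ by integers modulo $5$. The basis $dx/y$, $x\,dx/y$ shows that $H^{1,0}(C_1)$ has the characters $1,2$, and that $H^{1,0}(C_2)$ has the characters $3,1$. Put
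$$N:=\{(a,b,c)\in\mu_5^3\mid abc=1\},\qquad X:=({\mathcal C}\times C_1\times C_2)/N.$$
A non-trivial element of $N$ has at least two non-trivial coordinates. Its fixed locus therefore has codimension at least $2$ in every fiber. So the fibers of $f:X\to S$ are Cohen-Macaulay and semi-log canonical, with ample canonical class. The sheaves $\om_{X/S}^{[k]}$ are the invariant parts of the direct images of line bundles, so they are flat and commute with base change. Thus $f$ is a family of stable varieties. Its general fiber has quotient singularities, which are rational.
\sk
The characters of $\mu_5^3$ which are trivial on $N$ are the $(i,i,i)$. Since $1$ is the only character common to $H^{1,0}(C_1)$ and $H^{1,0}(C_2)$, we get for general $s$
$$H^{3,0}(X_s)=H^{1,0}(C_s)_1\otimes H^{1,0}(C_1)_1\otimes H^{1,0}(C_2)_1.
\leqno(2.5.1)$$
Let $K_B$ be the canonical class of $B=B_s$, and let $\xi$ be a class of order $5$ defining the covering, so that $H^{1,0}(C_s)_i=H^0(B,K_B+i\xi)$. For $i\ne0$ this space is spanned by a single section $\om_i$, and $H^1(C_s)_i$ has rank $2$. The codifferential of its period map on $M_2$ is spanned by
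$$0\ne\om_i\om_{-i}\in H^0(B,2K_B).$$
By (2.5.1) we obtain $\nu(\la_3)=1$. Moreover $\T_3$ contains the flat span of the line (2.5.1) together with its Galois conjugates. So
$$\textstyle\T_{3,\C}=\bigoplus_{i=1}^4H^1(C_s)_i\otimes H^1(C_1)_i\otimes H^1(C_2)_i,$$
and $r_3$ is the dimension of the span of $\om_1\om_{-1}$ and $\om_2\om_{-2}$.
\sk
We claim that these two sections are independent. Denote the hyperelliptic involution by $p\mapsto p'$. If ${\rm div}\,\om_1=p+q$, then ${\rm div}\,\om_{-1}=p'+q'$. Suppose that the two products are proportional. Since ${\rm div}\,\om_2$ is not a canonical divisor, it is then one of
$$p+q,\qquad p'+q',\qquad p+q',\qquad p'+q.$$
The first two cases give $\xi=0$ and $3\xi=0$. In the third, $2\xi\sim p-q$. Together with $\xi\sim p+q-K_B$, this gives $K_B-\xi\sim2q$. So $p'+q'=2q$, whence $p=q=q'$ and $\xi=0$. The fourth case is symmetric to the third. All are impossible, and the claim is proved.
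\sk
Therefore $\nu(\la_3)=1<2=r_3$, and Theorem~1 gives $\kappa(\la_3)=-\infty$. This settles the case $n=3$. For $n>3$, multiply $X$ by $n-3$ copies of a fixed curve of genus $2$. This replaces $\det f_*\om_{X/S}$ by a positive power, so (3) still holds.\qed

\end{document}
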